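\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Hyperinvariant subspaces for all Bishop operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bishop operator $(T_\alpha f)(x)=xf(\{x+\alpha\})$ has a nontrivial closed hyperinvariant subspace in $L^p[0,1)$ for every irrational $\alpha$. The same holds for every weighted translation operator $(Tf)(x)=A(x)f(\tau x)$, where $\tau$ is an aperiodic automorphism of a standard probability space and $A$ is a bounded measurable scalar or matrix weight whose Lyapunov exponent is not $-\infty$. This extends results of \cite{Davie,Mac90,Flattot,CGMU}, which require arithmetic conditions on $\alpha$ and regularity of the weight.
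\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the weighted translation operators
\begin{equation}\label{model}
(Tf)(x)=A(x)f(\tau x)
\end{equation}
on $L^p=L^p(X,\mu;\C^d)$, $1\le p\le\infty$. Here $(X,\mu)$ is a standard probability space, and $\tau$ is an invertible measure preserving transformation which is aperiodic, that is, its periodic points form a null set. The weight $A$ is a bounded measurable function with values in the $d\times d$ matrices, and it may be singular. The best known examples are the Bishop operators
\begin{equation}\label{bishop}
(T_\alpha f)(x)=xf(\{x+\alpha\}),\qquad x\in[0,1),
\end{equation}
where $\alpha$ is irrational and $\{\cdot\}$ is the fractional part. Replacing the factor $x$ by a function $\phi\in L^\infty[0,1)$ gives the Bishop-type operators $T_{\phi,\alpha}$.

Let $S$ be a bounded operator on a Banach space $Y$. A closed subspace is \emph{hyperinvariant} if it is invariant under every bounded operator commuting with $S$, and \emph{nontrivial} if it differs from $\{0\}$ and $Y$. We say that $v\in Y$ is \emph{carried by} a compact set $K\subset\C$ if there is an analytic function $R:\C\setminus K\to Y$ with
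\begin{equation}\label{carried}
(z-S)R(z)=v,\qquad z\in\C\setminus K .
\end{equation}
Let $L(x)\in[-\infty,\infty)$ be the Lyapunov exponent of $(\tau,A)$, defined in (\ref{L}), and put $\ln 0=-\infty$.

We prove the following.

\begin{thm}\label{main}
Let $T$ be given by (\ref{model}).
\begin{enumerate}
\item Let $|\omega|=1$ and $t\ge0$, and suppose that $\mu\{L>\ln t\}>0$. Then, for $T$ acting on $L^\infty$, some nonzero $f$ is carried by a compact subset of the half-plane $\{z:\re(\bar\omega z)>t\}$.
\item If $\mu\{L>-\infty\}>0$, then $T$ has a nontrivial hyperinvariant subspace in $L^p$ for every $1\le p\le\infty$.
\item If $L=-\infty$ a.e., then no nonzero $f\in L^p$ is carried by a compact subset of $\C\setminus\{0\}$.
\end{enumerate}
\end{thm}

For $d=1$ the exponent $L$ is the Birkhoff average of $\ln|A|$. Since $\int_0^1\ln x\,dx=-1$, part (2) gives:

\begin{cor}\label{cor}
For every irrational $\alpha$ and every $1\le p\le\infty$, the Bishop operator $T_\alpha$ has a nontrivial hyperinvariant subspace in $L^p[0,1)$. So does $T_{\phi,\alpha}$ for every $\phi\in L^\infty[0,1)$ with $\ln|\phi|\in L^1[0,1)$.
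\end{cor}

\noindent{\bf Remark.} Part (2) follows from part (1) by a classical duality argument, and part (3) is elementary. The work lies in part (1).

\smallskip

In the 1950s Bishop proposed the operators (\ref{bishop}) as possible counterexamples to the invariant subspace problem; see \cite{Davie}, and \cite{CP} for a survey. The first answer was given by Davie in 1974.

\begin{thm}\cite{Davie}\label{davie}
If $\alpha$ is irrational and is not a Liouville number, then $T_\alpha$ has a nontrivial hyperinvariant subspace in $L^2[0,1)$.
\end{thm}

MacDonald extended this to a class of weights containing the functions analytic near $[0,1]$, again for non-Liouville $\alpha$ \cite{Mac90}, and treated multivariate analogues \cite{Mac91}. Let $q_n$ be the denominators of the continued fraction approximants of $\alpha$. Flattot \cite{Flattot} reached some Liouville numbers, namely those with $\ln q_{n+1}=O(q_n^{1/2-\varepsilon})$. The strongest earlier result known to us is due to Chamizo, Gallardo-Guti\'errez, Monsalve-L\'opez and Ubis.

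\begin{thm}\cite{CGMU}\label{cgmu}
If $\ln q_{n+1}=O\big(q_n/(\ln q_n)^3\big)$, then $T_\alpha$ has a nontrivial hyperinvariant subspace in $L^p[0,1)$, $1\le p<\infty$.
\end{thm}

These results rest on the method of Wermer \cite{Wermer} and Atzmon \cite{Atzmon}, which requires orbits of non-quasianalytic growth. It is also shown in \cite{CGMU} that Atzmon's theorem cannot be applied to $T_\alpha$ unless $\ln q_{n+1}=O(q_n/\ln q_n)$. Thus all $\alpha$ with
$$\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}>0,$$
a residual set, are beyond that method.

There is a parallel theory in finite von Neumann algebras. Haagerup and Schultz \cite{HS} constructed hyperinvariant subspaces for every operator in a II$_1$ factor whose Brown measure is not a point mass. The Brown measure of the analogue of (\ref{model}), $d=1$, in the crossed product was computed in \cite{DS}. These theorems do not apply to $T_\alpha$, which generates the von Neumann algebra of all bounded operators on $L^2[0,1)$.

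Corollary \ref{cor} therefore settles Bishop's problem for all irrational $\alpha$, and Theorem \ref{main} shows that neither the rotation nor the form of the weight matters. It covers every invertible operator of the form (\ref{model}). It also covers every non-quasinilpotent one with a continuous weight over an irrational rotation, see Remark \ref{quasinil}. By part (3), the hypothesis on $L$ is necessary for the vectors we construct to exist. We make no claim about invariant subspaces when $L=-\infty$ a.e.

Our argument loosely resembles the way Jitomirskaya and Yang \cite{JY} adapt Gordon's periodic approximation \cite{Gordon} to singular cocycles. In their argument partial products are only estimated from above, and the singularities enter through a single lower bound, on the product over a whole period \cite[Lemma 4.2]{JY}. Our estimates divide in a similar way. We repeat an orbit segment of length $N$ periodically. A lower bound on the product over the period then locates the eigenvalues of the periodic operator, and otherwise only $\|A\|_\infty$ is used.

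Two differences stand out. First, a determinant identity takes the place of the Cayley--Hamilton identity in Gordon's lemma. It shows that a fixed proportion of a spectral subspace of the periodic operator obeys resolvent bounds independent of $N$ (Lemma \ref{det}). This lemma is a matrix analogue of the lemma of Pliss \cite{Pliss}. Its proof uses Rota's renorming \cite{Rota}, and the use of determinants is close in spirit to \cite{HS}. Second, we use the periodic operator only at sites far from the ends of the segment. Hence the true orbit need not repeat, and no arithmetic condition appears.

\section{Preliminaries: cocycle, Lyapunov exponent, transposed operator}

We write $|\cdot|$ for the Euclidean norm on $\C^d$ and $\|\cdot\|$ for the corresponding matrix norm. After changes on a null set, $X$ is a standard Borel space, $\tau$ is a Borel automorphism, and $A$ is Borel and everywhere bounded. Put
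$$A_n(x)=A(x)A(\tau x)\cdots A(\tau^{n-1}x),$$
so that $T^nf=A_n\cdot(f\circ\tau^n)$. By the subadditive ergodic theorem \cite{Kingman}, the limit
\begin{equation}\label{L}
L(x)=\lim_{n\to\infty}\frac1n\ln\|A_n(x)\|\in[-\infty,\infty)
\end{equation}
exists for a.e. $x$.

We use the bilinear pairing $\langle f,g\rangle=\int f(x)^{\top}g(x)\,d\mu(x)$. It embeds $L^\infty$ continuously and injectively in $(L^p)^*$ for every $1\le p\le\infty$. For $g\in L^\infty$ we have $T^*g=T'g$, where
\begin{equation}\label{transposed}
(T'g)(x)=A'(x)g(\tau^{-1}x),\qquad A'(x)=A(\tau^{-1}x)^{\top}.
\end{equation}
Thus $T'$ is again of the form (\ref{model}). Its cocycle is $A'_n(x)=A_n(\tau^{-n}x)^{\top}$, so $\|A'_n\|$ and $\|A_n\|$ have the same distribution. Hence the Lyapunov exponents of $T'$ and $T$ have the same distribution.

For a bounded sequence $\ba=(a_j)_{j\in\Z}$ of $d\times d$ matrices, define the weighted shift
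$$(S_\ba w)(j)=a_jw(j+1),\qquad w\in\ell^\infty(\Z,\C^d).$$
The sequence $\ba(x)=(A(\tau^jx))_{j\in\Z}$ describes the action of $T$ along the orbit of $x$.

We need two standard facts. The first is a special case of the Arsenin--Kunugui uniformization theorem.

\begin{lemma}\label{selection}\cite[Theorem 18.18]{Kechris}
Let $\mathcal A,\mathcal W$ be compact metric spaces, let $\mathcal Z\subset\mathcal A\times\mathcal W$ be closed, and let $\mathcal Y$ be its projection to $\mathcal A$. There is a Borel map $s:\mathcal Y\to\mathcal W$ such that $(\ba,s(\ba))\in\mathcal Z$ for all $\ba\in\mathcal Y$.
\end{lemma}

\begin{lemma}\label{noreturn}
If $\mu(G)>0$ and $m\ge1$, there is $E\subset G$ with $\mu(E)>0$ and $E\cap\tau^jE=\emptyset$ for $0<|j|\le m$.
\end{lemma}

\begin{proof}
Let $B$ range over a countable algebra of Borel sets that separates points. The sets $B'=B\setminus\bigcup_{0<|j|\le m}\tau^jB$ cover all nonperiodic points. So $E=G\cap B'$ has positive measure for some $B$.
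\end{proof}

\begin{rem}\label{quasinil}
Let $\tau$ be a uniquely ergodic homeomorphism of a compact metric space and let $A$ be continuous. Then $L$ is a.e. constant. Apply the uniform upper bound of \cite[Theorem 1]{Furman} to the continuous subadditive cocycle $\max\{\ln\|A_n\|,-Mn\}$ and let $M\to\infty$. This shows that the spectral radius of $T$ is at most $e^L$. So in this setting Theorem \ref{main}(2) applies whenever $T$ is not quasinilpotent.
\end{rem}

\section{Existence of hyperinvariant subspaces}

The following criterion is classical in local spectral theory, see \cite{LN}, and it also underlies \cite{Atzmon}. We include the short proof.

\begin{thm}\label{criterion}
Let $S$ be a bounded operator on a Banach space $Y$. Suppose that $0\ne v\in Y$ is carried by $K$ for $S$, that $0\ne v'\in Y^*$ is carried by $K'$ for $S^*$, and that $K\cap K'=\emptyset$. Then $S$ has a nontrivial hyperinvariant subspace.
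\end{thm}

\begin{proof}
Let $R$ and $R'$ be the functions in (\ref{carried}) for $v$ and $v'$, and let $B$ commute with $S$. For $z\notin K\cup K'$,
$$\langle BR(z),v'\rangle=\langle BR(z),(z-S^*)R'(z)\rangle=\langle Bv,R'(z)\rangle .$$
The left side is analytic off $K$ and the right side is analytic off $K'$, so together they define an entire function. For large $|z|$ it equals
$$\langle B(z-S)^{-1}v,v'\rangle=z^{-1}\langle Bv,v'\rangle+O(|z|^{-2}).$$
By Liouville's theorem it vanishes, and hence $\langle Bv,v'\rangle=0$. The closure of $\{Bv:BS=SB\}$ is therefore a hyperinvariant subspace that contains $v$ and is annihilated by $v'$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Multiplying $A$ by a nonzero constant $c$ adds $\ln|c|$ to $L$ and multiplies the carrying sets by $c$. So in part (1) we may assume that $\omega=1$ and
\begin{equation}\label{normal}
\|A(x)\|\le1\quad\text{for all }x .
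\end{equation}
The next lemma provides solutions of (\ref{carried}) along single orbits, with summable tails. Its proof is postponed to Section \ref{sec:proof}.

\begin{lemma}\label{orbit}
Assume (\ref{normal}), and let $t\ge0$ satisfy $\mu\{L>\ln t\}>0$. There exist a compact set $K\subset\{\re z>t\}$, a Borel set $G$ with $\mu(G)>0$, functions $v_j\in L^\infty(G;\C^d)$ and analytic maps $Q_j:\C\setminus K\to L^\infty(G;\C^d)$, $j\in\Z$, with the following properties. For all $j\in\Z$ and $z\notin K$,
\begin{equation}\label{orbiteq}
zQ_j(z)-(A\circ\tau^j)\,Q_{j+1}(z)=v_j .
\end{equation}
Moreover, $|v_0|=1$ a.e. on $G$, and
\begin{equation}\label{orbitbound}
\|v_j\|_\infty\le\frac{C}{1+j^2},\qquad \|Q_j(z)\|_\infty\le\frac{C(z)}{1+j^2},
\end{equation}
where $C(z)$ is bounded on compact subsets of $\C\setminus K$.
\end{lemma}

\emph{Part (1).} Choose $m$ such that $\sum_{|j|>m}\|v_j\|_\infty\le\frac12$, and let $E\subset G$ be given by Lemma \ref{noreturn}. Extend $v_j$ and $Q_j(z)$ by zero outside $G$, and set
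$$f=\sum_{j\in\Z}(\one_Ev_j)\circ\tau^{-j},\qquad F(z)=\sum_{j\in\Z}(\one_EQ_j(z))\circ\tau^{-j}.$$
By (\ref{orbitbound}) both series converge in $L^\infty$, the second one locally uniformly in $z$. Hence $F:\C\setminus K\to L^\infty$ is analytic. For any $h\in L^\infty$,
$$T(h\circ\tau^{-j-1})=\big((A\circ\tau^j)\,h\big)\circ\tau^{-j}.$$
Therefore, by (\ref{orbiteq}),
$$(z-T)F(z)=\sum_{j\in\Z}\Big(\one_E\big[zQ_j(z)-(A\circ\tau^j)Q_{j+1}(z)\big]\Big)\circ\tau^{-j}=f,$$
and $f$ is carried by $K$. On $E$, the terms of $f$ with $0<|j|\le m$ vanish. Thus $|f|\ge 1-\frac12$ a.e. on $E$, and $f\ne0$.

\smallskip

\emph{Part (2).} Apply part (1) with $t=0$ twice: to $T$ with $\omega=1$, and to the operator $T'$ of (\ref{transposed}) with $\omega=-1$. We obtain nonzero $f,g\in L^\infty$, carried for $T$ and $T'$ by compact subsets of $\{\re z>0\}$ and $\{\re z<0\}$, respectively. The space $L^\infty$ embeds continuously in both $L^p$ and $(L^p)^*$, and $T^*=T'$ on it. So Theorem \ref{criterion} applies with $Y=L^p$, $v=f$ and $v'=g$.

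\smallskip

\emph{Part (3).} Suppose that $(z-T)R(z)=f$ near $z=0$, where $R(z)=\sum_{n\ge0}z^nf_n$ and $\|f_n\|_p\le Cb^n$. Comparing coefficients gives $f=-Tf_0$ and $f_{n-1}=Tf_n$ for $n\ge 1$. Hence $f=-T^{n+1}f_n$, and
$$|f(x)|\le\|A_{n+1}(x)\|\,|f_n(\tau^{n+1}x)| .$$
Since $\sum_n(2b)^{-n}\|f_n\circ\tau^{n+1}\|_1<\infty$, the last factor is $O((2b)^n)$ for a.e. $x$. Since $L=-\infty$, we have $\|A_n(x)\|^{1/n}\to0$ a.e. Letting $n\to\infty$ gives $f=0$. \qed

\section{Key lemmas}

The point of the first lemma is that its constants depend neither on the dimension nor on the angles between eigenvectors.

\begin{lemma}\label{det}
Let $0<s<1$ and $\kappa>0$. Let $B$ be an operator on an $n$-dimensional Hilbert space. Assume that all eigenvalues of $B$ have modulus at most $s$, and that $\|Bw\|\ge\kappa\|w\|$ for all $w$. Then there is a subspace $W$ such that
$$\dim W\ge\frac{\ln(1/s)}{\ln(1+\kappa^{-2})}\,n$$
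and
$$\|B^kw\|\le(1-s)^{-1/2}\|w\|\qquad\text{for all }w\in W,\ k\ge0 .$$
\end{lemma}

\begin{proof}
The spectral radius of $B$ is less than $1$, so the series
$$M=\sum_{k\ge0}(B^*)^kB^k$$
converges. It satisfies $M-I=B^*MB$ and $M\ge I+B^*B\ge(1+\kappa^2)I$. Let $m_1,\dots,m_n$ be the eigenvalues of $M$. Taking determinants in $M-I=B^*MB$ and dividing by $\det M$, we get
\begin{equation}\label{detid}
\prod_{i=1}^n\Big(1-\frac1{m_i}\Big)=|\det B|^2\le s^{2n}.
\end{equation}
Let $W$ be the span of the eigenvectors of $M$ with $m_i\le(1-s)^{-1}$, and let $\ell=\dim W$. Every factor in (\ref{detid}) is at least $(1+\kappa^{-2})^{-1}$, and the $n-\ell$ factors with $m_i>(1-s)^{-1}$ exceed $s$. Hence
$$s^{2n}\ge(1+\kappa^{-2})^{-\ell}s^{n-\ell}\ge(1+\kappa^{-2})^{-\ell}s^{n},$$
which is the stated bound on $\ell$. For $w\in W$ we have
$$\|B^kw\|^2\le (Mw,w)\le(1-s)^{-1}\|w\|^2 .\qedhere$$
\end{proof}

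We now apply this to periodic weighted shifts. The only lower bound imposed on the weights is (\ref{period}), on their product over one period.

\begin{lemma}\label{periodic}
Let $0<\rho<1$ and $2-\rho<r<2$. There are constants $c_1,C_1>0$, depending only on $\rho,r,d$, for which the following holds. Let $N\ge2$, and let $a_0,\dots,a_{N-1}$ be $d\times d$ matrices of norm at most $1$ with
\begin{equation}\label{period}
\|a_0a_1\cdots a_{N-1}\|\ge\rho^N .
\end{equation}
Then there are an $N$-periodic sequence $\bb$ of matrices of norm at most $1$, with $b_j=a_j$ for $0\le j\le N-2$, and a set $J\subset\{0,\dots,N-1\}$ with $\#J\ge c_1N$, such that for each $j\in J$ some $w\in\ell^\infty(\Z,\C^d)$ satisfies
\begin{equation}\label{geometric}
|w(j)|=1,\qquad\|(S_\bb-2)^kw\|_\infty\le C_1r^k\quad\text{for all }k\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $P=a_0\cdots a_{N-1}$, and write $\|P\|=\sigma^N$ with $\rho\le\sigma\le1$. By the polar decomposition there is a unitary matrix $U$ with $PU=(PP^*)^{1/2}$. Let $b_{N-1}=a_{N-1}U$, and define the other $b_j$ as in the statement. Then
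$$b_0\cdots b_{N-1}e=\sigma^Ne$$
for some unit vector $e$.

Let $\mathcal H$ be the space of $N$-periodic sequences in $\C^d$, with the norm given by $\|w\|_2^2=\sum_{j=0}^{N-1}|w(j)|^2$. The operator $S_\bb$ is a contraction of $\mathcal H$. Every $\lambda$ with $\lambda^N=\sigma^N$ is one of its eigenvalues. Indeed, set $w(N)=e$ and $w(j)=\lambda^{-1}b_jw(j+1)$ for $j=N-1,\dots,0$. Then $w(0)=e$, so $w$ extends to a periodic eigenvector.

Let $\theta_0=(r-2+\rho)/2\in(0,\frac12)$. Consider the eigenvalues $\lambda=\sigma e^{2\pi il/N}$ with $l\in\Z$ and $0\le2\pi l/N\le\theta_0$. There are at least $\theta_0N/(2\pi)$ of them, and they satisfy
$$|\lambda-2|\le2-\sigma+\theta_0\le r-\theta_0 .$$
Choose one eigenvector for each of them, and let $\mathcal E\subset\mathcal H$ be the span of these vectors. The operator
$$B=r^{-1}(S_\bb-2)|_{\mathcal E}$$
has all its eigenvalues of modulus at most $s=1-\theta_0/r$. Since $\|S_\bb\|\le1$ and $r<2$, it also satisfies $\|Bw\|_2\ge\frac12\|w\|_2$. Lemma \ref{det} gives a subspace $W\subset\mathcal E$ with
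\begin{equation}\label{W}
\dim W\ge c_0N,\qquad\|(S_\bb-2)^ku\|_2\le C_0r^k\|u\|_2\quad(u\in W,\ k\ge0),
\end{equation}
where $c_0=\theta_0\ln(1/s)/(2\pi\ln5)$ and $C_0=(1-s)^{-1/2}$.

Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto $W$. Let $e_{j,i}$, $0\le j<N$, $1\le i\le d$, be the standard orthonormal basis of $\mathcal H$. The $dN$ numbers $\|\Pi e_{j,i}\|_2^2$ are at most $1$, and their sum is $\dim W\ge c_0N$. So at least $c_0N/2$ of them are at least $c_1:=c_0/(2d)$. Let $J$ be the set of indices $j$ that occur among these pairs $(j,i)$. Then $\#J\ge c_1N$.

For such a pair put $u=\Pi e_{j,i}$. Then $\|u\|_2\le1$ and
$$|u(j)|\ge(u,e_{j,i})=\|u\|_2^2\ge c_1 .$$
Since $\|\cdot\|_\infty\le\|\cdot\|_2$ on $\mathcal H$, it follows from (\ref{W}) that $w=u/|u(j)|$ satisfies (\ref{geometric}) with $C_1=C_0/c_1$.
\end{proof}

\section{Proof of Lemma \ref{orbit}}\label{sec:proof}

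Choose $\rho>t$ with $\mu\{L>\ln\rho\}=2\eta>0$. By (\ref{normal}) we have $L\le0$, so $\rho<1$. By (\ref{L}) and Fatou's lemma, the sets
$$X_N=\{x:\|A_N(x)\|\ge\rho^N\}$$
satisfy $\mu(X_N)\ge\eta$ for all large $N$. Fix $r$ with $2-\rho<r<2-t$, and let $c_1,C_1$ be as in Lemma \ref{periodic}. The disc $D=\{z:|z-2|\le r\}$ lies in $\{\re z>t\}$.

\subsection*{Step 1: from periodic sequences to a set of orbits of positive measure}

Let $\mathcal A$ be the set of sequences $\ba=(a_j)_{j\in\Z}$ of $d\times d$ matrices of norm at most $1$. Let $\mathcal W$ be the set of $w\in\ell^\infty(\Z,\C^d)$ with $\|w\|_\infty\le C_1$ and $|w(0)|=1$. Both are compact and metrizable in the product topology. For $m\ge1$ let $\mathcal Z_m\subset\mathcal A\times\mathcal W$ consist of the pairs $(\ba,w)$ such that
\begin{equation}\label{Zm}
\big|\big((S_\ba-2)^kw\big)(i)\big|\le C_1r^k\qquad\text{for }0\le k\le m,\ |i|\le m .
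\end{equation}
The sets $\mathcal Z_m$ are closed and decrease with $m$. Condition (\ref{Zm}) involves only the matrices $a_i$ with $|i|\le2m$. Let $\mathcal Y_m$ be the projection of $\mathcal Z_m$ to $\mathcal A$, a compact set, and put
$$G_m=\{x\in X:\ba(x)\in\mathcal Y_m\}.$$

Take $x\in X_N$ and apply Lemma \ref{periodic} to the matrices $a_j=A(\tau^jx)$, $0\le j<N$. Let $j\in J$ satisfy $2m\le j\le N-2-2m$, and let $w$ be as in (\ref{geometric}). The shifted pair $\big((b_{i+j})_i,(w(i+j))_i\big)$ belongs to $\mathcal Z_m$. Also $b_{i+j}=A(\tau^{i+j}x)$ for $|i|\le2m$. Hence $\tau^jx\in G_m$. We have excluded at most $4m+1$ elements of $J$, so
$$\sum_{j=0}^{N-1}\one_{G_m}(\tau^jx)\ge c_1N-4m-1\qquad\text{for }x\in X_N .$$
Integrating over $X$ gives $N\mu(G_m)\ge\eta(c_1N-4m-1)$ for large $N$. Letting $N\to\infty$ we find $\mu(G_m)\ge\eta c_1$. This bound does not depend on $m$, so $G=\bigcap_mG_m$ has measure at least $\eta c_1$.

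By compactness, $\bigcap_m\mathcal Y_m$ is the projection of $\mathcal Z=\bigcap_m\mathcal Z_m$. Lemma \ref{selection} now yields a Borel map $y\mapsto w_y$ from $G$ to $\mathcal W$ such that
\begin{equation}\label{wy}
|w_y(0)|=1,\qquad\|(S_{\ba(y)}-2)^kw_y\|_\infty\le C_1r^k\quad\text{for all }k\ge0,\ y\in G .
\end{equation}

\subsection*{Step 2: the resolvent along an orbit}

For $j\in\Z$ and $k\ge0$ define $u_{j,k}\in L^\infty(G;\C^d)$ by
$$u_{j,k}(y)=\big((S_{\ba(y)}-2)^kw_y\big)(j).$$
Then $\|u_{j,k}\|_\infty\le C_1r^k$ by (\ref{wy}), and
$$(A\circ\tau^j)\,u_{j+1,k}=u_{j,k+1}+2u_{j,k}.$$
The series
$$R_j(z)=\sum_{k\ge0}(z-2)^{-k-1}u_{j,k}$$
defines an analytic map from $\C\setminus D$ to $L^\infty(G;\C^d)$, with
\begin{equation}\label{Rbound}
\|R_j(z)\|_\infty\le\frac{C_1}{|z-2|-r}\qquad\text{for all }j\in\Z .
\end{equation}
The resulting sum telescopes:
\begin{equation}\label{Req}
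zR_j(z)-(A\circ\tau^j)R_{j+1}(z)=\sum_{k\ge0}\Big(\frac{u_{j,k}}{(z-2)^{k}}-\frac{u_{j,k+1}}{(z-2)^{k+1}}\Big)=u_{j,0}.
\end{equation}

\subsection*{Step 3: decay along the orbit}

It remains to obtain decay in $j$. We use the circular symmetry of weighted shifts, together with a smooth cutoff on the circle as in \cite{Wermer,Davie}. Choose $\varepsilon>0$ so small that the compact set
$$K=\bigcup_{|\theta|\le\varepsilon}e^{i\theta}D$$
lies in $\{\re z>t\}$. Fix $\chi\in C_c^\infty(-\varepsilon,\varepsilon)$ with $\int\chi=1$. For $z\notin K$ define
$$v_j=\Big(\int\chi(\theta)e^{ij\theta}\,d\theta\Big)u_{j,0},\qquad
Q_j(z)=\int\chi(\theta)e^{i(j-1)\theta}R_j(e^{-i\theta}z)\,d\theta .$$
Here $e^{-i\theta}z\notin D$ for $|\theta|\le\varepsilon$, so $Q_j$ is well defined and analytic on $\C\setminus K$. Using (\ref{Req}) at the point $e^{-i\theta}z$, we obtain
\begin{align*}
&zQ_j(z)-(A\circ\tau^j)Q_{j+1}(z)\\
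&\qquad=\int\chi(\theta)e^{ij\theta}\Big[e^{-i\theta}z\,R_j(e^{-i\theta}z)-(A\circ\tau^j)R_{j+1}(e^{-i\theta}z)\Big]d\theta=v_j .
\end{align*}
This is (\ref{orbiteq}). Also $v_0=u_{0,0}$, so $|v_0|=1$ on $G$ by (\ref{wy}).

Finally, let $z$ range over a compact subset of $\C\setminus K$. Then the points $e^{-i\theta}z$, $|\theta|\le\varepsilon$, stay in a compact subset of $\C\setminus D$. By (\ref{Rbound}) and Cauchy's estimates, $R_j(e^{-i\theta}z)$ and its first two derivatives in $\theta$ are bounded in $L^\infty(G;\C^d)$, uniformly in $j$, $\theta$ and $z$. Two integrations by parts in the integrals defining $v_j$ and $Q_j$ give (\ref{orbitbound}). \qed

\end{document}
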